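\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,citecolor=magenta,linkcolor=black]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bT}{\mathbf{T}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}

\theoremstyle{plain}
\newtheorem{thmi}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
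\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The discriminant in the canonical bundle formula]{On the discriminant in the canonical bundle formula in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To the generic fibre of a log Calabi--Yau fibration in characteristic $p>0$ we attach a weighted collection of purely inseparable covers of the base. It carries a canonical bundle formula with a discriminant and an effective moduli part on all birational models at once, and its log discrepancies bound those of the total space from below. The characteristic and the relative dimension $d$ are arbitrary, and only the generic fibre, not the geometric one, has to be log canonical. For $d\geq4$ we assume log resolutions in dimension $d$; without them we prove a weaker formula with an arbitrarily small ample error. We also show that $d$ different covers can be necessary.
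\end{abstract}

\section{Introduction}
Inductive arguments in the Minimal Model Program pass from a log Calabi--Yau fibration to its base. In characteristic zero this is done by the canonical bundle formula (see \cite{FM00,Amb04}), which performs two tasks. It descends the log canonical divisor to an adjoint divisor on the base. It also records the singularities of the fibration in a discriminant, compatibly with every blow-up of the base.

In characteristic $p>0$ even the first task cannot be carried out in general. Witaszek found a substitute \cite[Theorem 3.4]{Wit21}. Let $\phi\colon X\to Z$ be a contraction whose generic fibre is a smooth curve, and let $(X,\Delta)$ be log canonical with $K_X+\Delta\sim_\Q\phi^*L$. Then
\begin{equation}\label{eq:wit}
f^*L\sim_\Q tf^*K_Z+(1-t)(K_T+\Delta_T)
\end{equation}
for a finite purely inseparable $f\colon T\to Z$, some $t\in[0,1]$ and some $\Delta_T\geq0$. He pointed out that this says nothing about singularities, and suggested looking for a ``weighted scheme'' between $T$ and $Z$.

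The purpose of this article is to address the second task, in any relative dimension. We call a finite purely inseparable morphism from a normal variety a \emph{cover}. A \emph{weighted cover} of $Z$ is a finite formal sum $\bT=\sum t_iT_i$ of distinct covers $f_i\colon T_i\to Z$, with $t_i\in\Q_{>0}$ and $\sum t_i=1$. Its canonical divisor is the $\Q$-divisor
\[
K_\bT=\sum_i \frac{t_i}{\deg f_i}\,f_{i*}K_{T_i}
\]
on $Z$. Suppose that $K_\bT+B$ is $\Q$-Cartier. Let $P$ be a prime divisor on a normal birational model $g\colon Z'\to Z$. The normalisations of $Z'$ in the fields $k(T_i)$ form a weighted cover $\bT'$, with ramification indices $e_i$ over $P$. We write $K_{\bT'}+B'=g^*(K_\bT+B)$ and define the \emph{log discrepancy}
\[
a(P;\bT,B)=w_P-\coeff_PB',\qquad w_P=\sum_i t_i/e_i .
\]
For a single cover this is the usual log discrepancy of $(T,f^*B)$ along the valuation extending $\ord_P$. It is to be compared with the log canonical threshold
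\[
c_P=\inf\bigl\{a(E;X,\Delta)/e \;\big|\; \ord_E|_{k(Z)}=e\cdot\ord_P,\ e\geq1\bigr\},
\]
where $E$ runs over prime divisors over $X$.

\begin{thmi}[see Theorem \ref{thm:main}]\label{thmi:main}
Let $(X,\Delta)$ be a quasi-projective log pair over an algebraically closed field $k$ of characteristic $p>0$. Let $\phi\colon X\to Z$ be a contraction of relative dimension $d$ such that $K_X+\Delta\sim_\Q\phi^*L$ for a $\Q$-Cartier $\Q$-divisor $L$, and such that the generic fibre $(X_\eta,\Delta_\eta)$ is log canonical. Assume that $d\leq3$, or that log resolutions exist in dimension $d$ over $k(Z)$. Then
\[
L\sim_\Q K_\bT+B
\]
for a weighted cover $\bT$ and an effective $\Q$-divisor $B$ with the following properties.
\begin{enumerate}
\item $a(P;\bT,B)\leq c_P$ for every prime divisor $P$ over $Z$.
\item The fields $k(T_i)$ and the weights $t_i$ depend only on $(X_\eta,\Delta_\eta)$.
\item If $\phi$ is separable and $(X_\eta,\Delta_\eta)$ is klt, then $Z$ itself has positive weight in $\bT$. If $X_\eta$ is smooth and $c\in[1,\infty]$ is the log canonical threshold of $\Delta_\eta$, then the weight of $Z$ is at least $1-1/c$.
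\end{enumerate}
\end{thmi}

The formal sum $\sum(w_P-c_P)P$ is the discriminant. For $\bT=Z$ it is the classical one. Part (1) says that the boundary dominates the discriminant on every birational model, that is, the moduli part is effective as a b-divisor. Consequently $(X,\Delta)$ is log canonical over any open set on which $(\bT,B)$ is, and every vertical non-klt centre of $(X,\Delta)$ maps onto a non-klt centre of $(\bT,B)$. Theorem \ref{thm:main} also allows $\Delta_\eta$ to have a negative part of numerical dimension zero, so that no minimal model of the generic fibre is needed.

The descent of the canonical class survives without resolution of singularities, up to a small error.

\begin{thmi}\label{thmi:nores}
Take $(X,\Delta)$, $\phi$ and $L$ as in Theorem \ref{thmi:main}, with $d$ arbitrary and with no assumption on resolutions. For every ample $\Q$-divisor $H$ on $Z$ there are a weighted cover $\bT$ and an effective $\Q$-divisor $B$ such that $L+H\sim_\Q K_\bT+B$.
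\end{thmi}

One would hope that \eqref{eq:wit} holds as it stands in every relative dimension. This is false for all $p$ and all $d\geq2$, even when $\Delta_T$ is only required to be pseudo-effective.

\begin{thmi}\label{thmi:example}
For all $p>0$ and $d\geq1$ there are a smooth morphism $\phi\colon X\to Z$ of smooth projective varieties with fibres $(\PP^1)^d$, and a simple normal crossing klt pair $(X,\Delta)$ with $K_X+\Delta\sim_\Q\phi^*L$, such that the following holds. Every weighted cover $\bT$ for which $L-K_\bT$ is pseudo-effective involves at least $d$ covers other than $Z$.
\end{thmi}

Two things are not proved here. The comparison in (1) is one-sided: we do not claim that $(\bT,B)$ can be chosen log canonical when $(X,\Delta)$ is. Nor do we bound the number of covers from above. In particular, for $d=1$ our method does not reproduce the two-term shape of \eqref{eq:wit}.

Let us describe the earlier work. When the geometric generic fibre is log canonical, formulas on $Z$ itself were obtained in relative dimension one in \cite{CTX15} and \cite[Proposition 3.2]{Wit21}. Under the same assumption, Benozzo \cite{Ben23} proved that the moduli part over a curve is nef, assuming the Minimal Model Program, inversion of adjunction and log resolutions. Globally $F$-split fibres are treated in \cite{DS17,Eji17}. The closest work to ours, apart from \cite{Wit21}, is that of Chen, Wang and Zhang \cite{CWZ23}. They extend \eqref{eq:wit} to separable fibrations in singular curves, using two covers and obtaining a positive coefficient of $K_Z$ in the klt case. They also treat inseparable fibrations in curves over bases of maximal Albanese dimension. Over such bases, Ejiri and Patakfalvi \cite{EP23} prove positivity theorems in any relative dimension when the generic fibre is strongly $F$-regular.

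\subsection*{An idea of the proof of Theorem \ref{thmi:main}}
We work with all divisorial valuations of $K=k(Z)$ simultaneously. By a separation argument it suffices to fix a degree function, with values in an ordered vector space, and to find one cover $T$ whose canonical class has degree at most that of $L$.

Consider the Harder--Narasimhan filtrations of the spaces $H^0(X_\eta,\omega(mA))$ over the perfect closure of $K$. The cover $T$ is the field of definition of one of their steps. Replacing this step by the smallest $K$-rational subspace containing it lowers slopes by at most the degree of $K_Z-K_T$ (Proposition \ref{prop:descent}). The resulting $K$-rational filtrations are compatible with the Cartier operator.

Let $\theta$ be a pluricanonical form trivialising $r(K_{X_\eta}+\Delta_\eta)$. Log canonicity yields an identity $1=Q(\sigma_1^r/\theta,\dots,\sigma_j^r/\theta)$, where $Q$ is a polynomial without constant term and the $\sigma_i$ are logarithmic forms. These forms are fixed by the Cartier operator. The identity bounds their slopes from below, the Cartier operator bounds them from above, and the two bounds give the required inequality.

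\subsection{Outline of the paper}
Section \ref{s:prelim} sets up slopes. Theorem \ref{thmi:main} is proved in Section \ref{s:cbf}, Theorem \ref{thmi:nores} in Section \ref{s:nores}, and Theorem \ref{thmi:example} in Section \ref{s:example}.

\subsection{Notation and conventions}
\begin{itemize}
\item The field $k$ is algebraically closed of characteristic $p>0$, and $\Fr$ is the absolute Frobenius.
\item A \emph{sub-log pair} $(X,\Delta)$ is a normal variety with a $\Q$-divisor such that $K_X+\Delta$ is $\Q$-Cartier. It is a \emph{log pair} if $\Delta\geq0$. Log discrepancies are written $a(E;X,\Delta)$.
\item A \emph{contraction} is a projective morphism $\phi\colon X\to Z$ of normal varieties with $\phi_*\cO_X=\cO_Z$. We put $F=k(X)$, $K=k(Z)$ and $n=\dim X$, and write $\KK$ for the perfect closure of $K$. Differential forms are taken over $k$, also on $X_\eta$.
\item Pull-back along a cover identifies the groups $\Cl(\cdot)_\Q$ and their effective cones.
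\item \emph{Log resolutions exist in dimension $d$ over $K$} if every projective $K$-variety of dimension $d$ with a proper closed subset has a regular proper birational model on which the preimage of the subset is a simple normal crossing divisor. This holds for $d\leq3$ \cite{CP19,CJS20}.
\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{Logarithmic forms and divisorial valuations}
Put $\omega_F=\bigwedge^n\Omega_{F/k}$. A \emph{logarithmic form} is a non-zero form $\sigma=\dlog x_1\wedge\dots\wedge\dlog x_n$. The $x_i$ are then a separating transcendence basis, and every $g\in F$ is uniquely $\sum_I g_I^px^I$ with $I\in\{0,\dots,p-1\}^n$. The Cartier operator $C\colon\omega_F\to\omega_F$ is given by $C(g\sigma)=g_0\sigma$, and it does not depend on $\sigma$.

Let $E$ be a prime divisor over $X$. Take a uniformiser $x_1$, and units $x_2,\dots,x_n$ lifting a separating transcendence basis of $k(E)$. We call these \emph{coordinates at $E$}. Then $\ord_E\sigma=-1$ and $\ord_Eg=\min_I\ord_E(g_I^px^I)$. Hence
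\begin{equation}\label{eq:cartier}
p\ord_E(C\zeta)\geq\ord_E\zeta-(p-1)\qquad\text{for all }\zeta\in\omega_F .
\end{equation}

By Abhyankar's inequality and Zariski's criterion \cite[Lemma 2.45]{KM98}, a divisorial valuation restricts to a trivial or a divisorial valuation on every subfield containing $k$.

Let $V$ be a finite-dimensional vector space over a field with a $\Q$-valued valuation $v$. A \emph{norm} on $V$ is a function of the form $\ord(\sum a_is_i)=\min_i(v(a_i)+o_i)$, with $o_i\in\Q$, for some basis $(s_i)$. Such a basis is called orthogonal. Every flag has an adapted orthogonal basis. Norms pass to subspaces, quotients, duals, tensor and exterior powers, and extensions of scalars.

\begin{lemma}\label{lem:norm}
Suppose that $\ord_E|_K=e\ord_P$ with $e\geq1$. Then $\frac1e\ord_E$ is a norm on every finite-dimensional $K$-subspace $V$ of $F$ or of $\omega_F$.
\end{lemma}
\begin{proof}
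It suffices to treat $F$. Let $\widehat K\subseteq\widehat F$ be the completions. The extension $\widehat K/K$ is separable by excellence, and $K$ is algebraically closed in $F$. So $F\otimes_K\widehat K$ is a domain. Choose units $y_1,\dots,y_d\in F$ whose residues are algebraically independent over $k(P)$. They are algebraically independent over $\widehat K$. Thus the map $F\otimes_K\widehat K\to\widehat F$ is injective on $K(y)\otimes_K\widehat K$. Its source is a domain which is finite over this subring, so the map is injective.

Therefore $\frac1e\ord_E$ is finite on the non-zero vectors of $V\otimes_K\widehat K$. As $\widehat K$ is complete and discretely valued, there is an orthogonal basis. Any sufficiently close basis of $V$ is orthogonal too.
\end{proof}

\subsection{Bundles and degree functions}
The following is a variant of the notion of an adelic vector bundle \cite{CM20}.

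Fix a family $\Pi$ of \emph{places}. A place is a pair $(P,e)$, where $P$ is a prime divisor on a normal model of $K$ and $e\geq1$ is an integer. Repetitions are allowed. Each $\ord_P$ extends uniquely to $\KK$. Let $\Cl(\Pi)$ be the space of all functions $\Pi\to\Q$, modulo those of the form $(\ord_Ph)$ with $h\in K^*\otimes\Q$. A class is \emph{effective} if it has a non-negative representative.

Let $K\subseteq K'\subseteq\KK$. A \emph{bundle} over $K'$ is a finite-dimensional $K'$-vector space $V$ with a norm at each place $(P,e)$, taking its values in $\frac1e\Z+\ord_P(K'^*)$. A \emph{morphism} is a linear map which does not decrease $\ord$ at any place. The class $c_1(V)\in\Cl(\Pi)$ is given by the orders of a non-zero vector of $\det V$. It is additive in exact sequences with the induced norms, and it is unchanged by extension of scalars.

A \emph{degree function} is a $\Q$-linear map $\deg\colon\Cl(\Pi)\to\Gamma$ to a totally ordered $\Q$-vector space which is non-negative on effective classes. We allow non-archimedean $\Gamma$ in order to detect effectivity rather than pseudo-effectivity.

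\begin{lemma}\label{lem:sep}
Let $\ell$ be a class and let $(\gamma_i)$ be a family of classes. Suppose that for every degree function there is an $i$ with $\deg\ell\geq\deg\gamma_i$. Then $\ell-\sum t_i\gamma_i$ is effective for some finite rational convex combination $\sum t_i\gamma_i$.
\end{lemma}
\begin{proof}
Suppose not. Let $\mathcal C$ be the rational convex cone generated by the effective classes and the $\gamma_i-\ell$, and let $W=\mathcal C\cap-\mathcal C$. If $\gamma_i-\ell$ lay in $W$, there would be a relation $(\gamma_i-\ell)+\sum a_j(\gamma_j-\ell)+b=0$ with $a_j\geq0$ and $b$ effective. This is excluded by our supposition. By Zorn's lemma, the partial order defined by $\mathcal C$ on $\Gamma=\Cl(\Pi)/W$ extends to a total order of $\Q$-vector spaces. The projection to $\Gamma$ is a degree function with $\deg\gamma_i>\deg\ell$ for all $i$, a contradiction.
\end{proof}

\begin{remark}\label{rem:sheaves}
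Let $\Pi$ consist of the prime divisors on $Z$, all with $e=1$. Then a torsion-free coherent sheaf on a cover of $Z$ defines a bundle. When only such bundles are used, all classes that occur lie in $\Cl(Z)_\Q$, and we may use this group in place of $\Cl(\Pi)$ throughout.
\end{remark}

\subsection{Harder--Narasimhan filtrations}
Fix a degree function and put $\mu(V)=\deg c_1(V)/\dim V$. Semistability, $\mu_{\min}$ and $\mu_{\max}$ always refer to $V_\KK$ and all its $\KK$-subspaces. For sheaves and a polarisation, the next lemma is Langer's theorem \cite[Theorem 2.7]{Lan04}. See \cite{And09,Pot20} for slopes in ordered groups.

\begin{lemma}
The slopes of the non-zero subspaces of a non-zero bundle $V$ over $\KK$ attain a maximum.
\end{lemma}
\begin{proof}
We use induction on the dimension. We may assume that some subspace $V'$ has $\mu(V')>\mu(V)$, and we take $V'$ of maximal dimension. Let $W\not\subseteq V'$ satisfy $\mu(W)\geq\mu(V)$. Then $\mu(W+V')\leq\mu(V)$, so
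\[
\mu\bigl(W/(W\cap V')\bigr)\leq\mu\bigl((W+V')/V'\bigr)<\mu(V).
\]
Hence $W\cap V'$ is non-zero and has a larger slope than $W$. The maximum for $V'$ is therefore the maximum for $V$.
\end{proof}

The usual formal arguments now give the Harder--Narasimhan filtration. For $\lambda\in\Gamma$, let $V^{\geq\lambda}$ be the largest subspace of $V_\KK$ with $\mu_{\min}\geq\lambda$. Then $\mu_{\max}(V_\KK/V^{\geq\lambda})<\lambda$. The condition $\mu_{\min}\geq\lambda$ passes to extensions and to targets of surjective morphisms. In particular morphisms respect the filtration.

We give $\Fr^*V$ the norms with $\ord(1\otimes s)=p\ord s$. Since $\Fr$ is an automorphism of $\KK$,
\begin{equation}\label{eq:frob}
(\Fr^*V)^{\geq p\lambda}=\Fr^*(V^{\geq\lambda}).
\end{equation}

The next proof is that of Ramanan and Ramanathan \cite{RR84}; compare \cite{Che09}.

\begin{proposition}\label{prop:tensor}
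We have $\mu_{\min}(V_1\otimes V_2)\geq\mu_{\min}(V_1)+\mu_{\min}(V_2)$, and dually for $\mu_{\max}$.
\end{proposition}
\begin{proof}
It suffices to show that $V_1\otimes V_2$ is semistable when $V_1$ and $V_2$ are. We work over $\KK$. Let $x\in W=\bigwedge^s(V_1\otimes V_2)$ generate the determinant of an $s$-dimensional subspace $G$.

We use the following consequence of \cite[Theorem 4.2]{Kem78} and \cite[Proposition 1.12]{RR84}, valid over any perfect field. There are gradings $V_i=\bigoplus_{a\in\Z}V_{i,a}$ with $\sum_aa\dim V_{i,a}=0$ and a rational number $c\geq0$ with this property. If $x_b\in W_b$ is the non-zero component of $x$ of lowest weight, then there is a homogeneous polynomial $Q$ on $W_b$, of some degree $N>0$, such that $Q(x_b)\neq0$ and
\[
Q(gy)=\prod_{i,a}\det(g_{i,a})^{N(s/\dim V_i+ca)}\,Q(y)\qquad\text{for }g\in\prod_{i,a}\mathrm{GL}(V_{i,a}).
\]
The gradings are trivial if $x$ is semistable for $\mathrm{SL}(V_1)\times\mathrm{SL}(V_2)$, and otherwise they come from Kempf's optimal one-parameter subgroup. Spaces of semi-invariants commute with field extension, so we may take $Q$ with coefficients in $k$ in graded bases.

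Give $V_{i,a}$ the norms of $V_{i,\geq a}/V_{i,>a}$. Then $Q(x_b)$ is a well-defined non-zero vector in the corresponding tensor product of determinant lines. At each place $\ord Q(x_b)\geq N\ord x$. To see this, extend the valued field and compute in adapted orthogonal bases of order zero. It follows that
\[
s\mu(G)\leq s\mu(V_1)+s\mu(V_2)+c\sum_{i,a}a\deg c_1(V_{i,a}).
\]
The last sum equals $\sum_{i,a}\bigl(\deg c_1(V_{i,\geq a})-\mu(V_i)\dim V_{i,\geq a}\bigr)$, which is at most zero by semistability.
\end{proof}

\section{A canonical bundle formula with discriminant}\label{s:cbf}

\subsection{Fields of definition}
Let $K'\subseteq\KK$ be finite over $K$. For a place $(P,e)$, let $P'$ be the prime divisor of $K'$ over $P$ and let $e'$ be its ramification index. We make $\omega_{K'}$ a bundle over $K'$ by
\begin{equation}\label{eq:omega}
\ord\tau=\frac{\ord_{P'}\tau+1}{e'}-\frac1{\lcm(e,e')},
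\end{equation}
where $\ord_{P'}$ is integer-valued. We put $\kappa_{K'}=c_1(\omega_{K'})$. In the setting of Remark \ref{rem:sheaves} this is the canonical class of the cover with function field $K'$.

For a bundle $V$ over $K$, let $V^{[\lambda]}\subseteq V$ be the smallest $K$-subspace whose extension to $\KK$ contains $V^{\geq\lambda}$.

\begin{proposition}\label{prop:descent}
Let $K'$ be the field of definition of $V^{\geq\lambda}$. Then
\[
\mu_{\min}(V^{[\lambda]})\geq\lambda+\deg(\kappa_{K'}-\kappa_K).
\]
\end{proposition}
\begin{proof}
We may assume that $K'\neq K$. Write $f^*$ for extension of scalars to $K'$. For a bundle $W$ over $K'$, let $f_*W$ be the underlying $K$-vector space, with the norm at $(P,e)$ rounded down to $\frac1e\Z$. This is a bundle, because $K'$ has an orthogonal $K$-basis at each place by finiteness of normalisation. An orthogonal basis of $V$ shows that $f_*(f^*V\otimes W)=V\otimes f_*W$.

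\emph{Step 1.} Let $\cA=f^*f_*K'=K'\otimes_KK'$, and let $I$ be the kernel of multiplication. It is nilpotent, and $I/I^2=\Omega_{K'/K}$. The bundle $\widetilde W=f^*f_*W$ is an $\cA$-module, and $\cA\otimes\widetilde W\to\widetilde W$ is a morphism.

The bijective morphism $\widetilde W/I\widetilde W\to W$ is an isometry. Indeed, given $0\neq w\in W$ and a place $(P,e)$, there is $a\in K'^*$ with $\ord(aw)\in\frac1e\Z$. Then $a^{-1}\otimes aw$ lifts $w$ and has the same order. We obtain surjective morphisms
\begin{equation}\label{eq:graded}
(I/I^2)^{\otimes j}\otimes W\longrightarrow I^j\widetilde W/I^{j+1}\widetilde W .
\end{equation}

\emph{Step 2.} We show that $\mu_{\min}(I/I^2)>0$. Let $G\subseteq f^*V$ be the subspace with $G_\KK=V^{\geq\lambda}$, and let $G'=f^*V/G$. The $\cA$-linear morphism $\widetilde G\to f^*V\otimes\cA\to G'\otimes\cA$ lands in $G'\otimes I$. By Step 1 it induces a morphism
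\[
G\to G'\otimes I/I^2,\qquad \sum a_is_i\mapsto\sum\bar s_i\otimes da_i\qquad(s_i\in V,\ a_i\in K').
\]
The field $K'$ is generated by the entries of the reduced echelon basis of $G$. Hence the associated morphism $G\otimes G'^\vee\to I/I^2$ is surjective. As $\mu_{\min}(G)\geq\lambda>\mu_{\max}(G')$, the claim follows from Proposition \ref{prop:tensor}. Together with \eqref{eq:graded}, this gives $\mu_{\min}(f_*W)\geq\mu_{\min}(W)$ for every $W$.

\emph{Step 3.} The Grothendieck trace $\Tr\colon\omega_{K'}\to\omega_K$ is non-zero and $K$-linear, and it sends forms regular at $P'$ to forms regular at $P$. Therefore $\ord_P(\Tr\tau)+1\geq(\ord_{P'}\tau+1)/e'$. For the norms \eqref{eq:omega} this gives $\ord(\Tr\tau)+\frac1e>\ord\tau$. So $\Tr\colon f_*\omega_{K'}\to\omega_K$ is a morphism.

Take $W=G\otimes\omega_{K'}\otimes f^*\omega_K^{-1}$ and consider the morphism
\[
f_*W\to V\otimes f_*\omega_{K'}\otimes\omega_K^{-1}\xrightarrow{\ \Tr\ }V .
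\]
The trace identifies $\omega_{K'}\otimes\omega_K^{-1}$ with $\mathrm{Hom}_K(K',K)$. Thus the image is spanned by the contractions of vectors of $G\subseteq K'\otimes_KV$ with all $K$-linear functionals on $K'$, and so it equals $V^{[\lambda]}$. Step 2 finishes the proof.
\end{proof}

For a non-zero vector $s$ in a bundle $V$ over $K$ we put
\[
\chi(s)=\max\{\lambda\mid s\in V^{\geq\lambda}\},\qquad
\psi(s)=\max\{\lambda\mid s\in V^{[\lambda]}\}-\deg\kappa_K,
\]
and $\chi(0)=\psi(0)=\infty$. Both functions are invariant under $K^*$, and the value on a sum is at least the minimum of the values on the summands.

\subsection{Slopes of forms on the generic fibre}\label{ss:forms}
Let $(X_\eta,\Delta_\eta)$ be a projective sub-log pair over $K$ with $H^0(X_\eta,\cO)=K$ and $K_{X_\eta}+\Delta_\eta\sim_\Q0$. Choose $\theta\in\omega_F^{\otimes r}$ whose divisor on $X_\eta$ is $-r\Delta_\eta$. Write $\Delta_\eta=\Delta^+-\Delta^-$ with $\Delta^\pm\geq0$ having no common components. We assume that $\Delta^-$ has \emph{numerical dimension zero}, meaning that $h^0(X_\eta,D+jr\Delta^-)$ is bounded in $j$ for every Weil divisor $D$. This is automatic when $\Delta_\eta\geq0$.

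Given an effective Cartier divisor $A$ on $X_\eta$, put $X^\circ=X_\eta\setminus\Supp\Delta^-$ and
\[
R_m=H^0(X^\circ,\cO(mA))\subseteq F,\qquad N_m=H^0(X^\circ,\omega(mA))\subseteq\omega_F\qquad(m\geq1).
\]
These spaces are finite-dimensional over $K$ and increase with $m$. By \eqref{eq:cartier} we have $C(N_{pm})\subseteq N_m$. Moreover $\zeta_1\cdots\zeta_r/\theta\in R_{rm}$ for $\zeta_i\in N_m$.

\begin{definition}\label{def:structure}
An \emph{integral structure} consists of bundle structures on all $R_m$ and $N_m$, and of a function $\ell\colon\Pi\to\Q$, such that at every place $(P,e)$ we have $re\ell\in\Z$ and
\begin{enumerate}
\item[(a)] $\ord(g\zeta)\geq\ord g+\ord\zeta$, for $g\in R_m$ and $\zeta$ in $R_{m'}$ or $N_{m'}$, the product being taken in degree $m+m'$;
\item[(b)] $p\ord(C\zeta)\geq\ord\zeta-(p-1)/e$, for $C\colon N_{pm}\to N_m$;
\item[(c)] $\ord(\zeta_1\cdots\zeta_r/\theta)\geq\sum\ord\zeta_i-r\ell$, for $\zeta_i\in N_m$.
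\end{enumerate}
\end{definition}

We write $\chi_m$ and $\psi_m$ for the functions $\chi$ and $\psi$ on $R_m$ or $N_m$. A logarithmic form is \emph{adapted} if $n-d$ of its coordinates $x_i$ lie in $K$. Such forms exist when $F/K$ is separable.

\begin{lemma}\label{lem:ineq}
Fix an integral structure and a degree function.
\begin{enumerate}
\item For $g,\zeta$ as in \emph{(a)}, we have $\chi_{m+m'}(g\zeta)\geq\chi_m(g)+\chi_{m'}(\zeta)$ and $\psi_{m+m'}(g\zeta)\geq\chi_m(g)+\psi_{m'}(\zeta)$.
\item For $\zeta\in N_m$, we have $\chi_{rm}(\zeta^r/\theta)\geq r(\chi_m(\zeta)-\deg\ell)$.
\item For each $\zeta\in N_m$ there is a finite extension $K'\subseteq\KK$ of $K$ with $\chi_m(\zeta)\geq\psi_m(\zeta)+\deg\kappa_{K'}$.
\item For $\zeta\in N_{pm}$, we have $\psi_{pm}(\zeta)\leq p\,\psi_m(C\zeta)$.
\item For an adapted logarithmic form $\xi\in N_m$, we have $\chi_{pm}(\xi)-\deg\kappa_K\leq p(\chi_m(\xi)-\deg\kappa_K)$.
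\end{enumerate}
\end{lemma}
\begin{proof}
Part (2) and the first half of (1) follow from Proposition \ref{prop:tensor}. By the same proposition, multiplication by $g$ sends the step $\lambda$ of the Harder--Narasimhan filtration into the step $\lambda+\chi_m(g)$. It is defined over $K$, so it does the same for the subspaces $(\cdot)^{[\lambda]}$. This gives the rest of (1). Part (3) is Proposition \ref{prop:descent}.

Duality for the Frobenius of $K$ turns $C$ into a $K$-linear map
\[
C^\sharp\colon N_{pm}\to\Fr^*N_m\otimes\omega_K^{1-p},\qquad C^\sharp\zeta=\sum_Iz^{-I}\otimes C(z^I\zeta)\otimes\tau^{1-p}.
\]
The formula holds for any logarithmic form $\tau=\bigwedge\dlog z_i$ of $K$, with exponents $I$ between $0$ and $p-1$. At a place $(P,e)$, take for $z$ coordinates at $P$. Then $\ord\tau=-1/e$, and (b) shows that every term has order at least $\ord\zeta$. So $C^\sharp$ is a morphism.

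Let $p\lambda'=\lambda+(p-1)\deg\kappa_K$. By \eqref{eq:frob}, $C^\sharp$ maps $N_{pm}^{\geq\lambda}$ into $\Fr^*(N_m^{\geq\lambda'})\otimes\omega_K^{1-p}$. Being defined over $K$, it maps $N_{pm}^{[\lambda]}$ into $\Fr^*(N_m^{[\lambda']})\otimes\omega_K^{1-p}$. The $z^{-I}$ form a basis of $K$ over $K^p$, so the term with $I=0$ shows that $C(N_{pm}^{[\lambda]})\subseteq N_m^{[\lambda']}$. This is (4).

For (5), take for $z$ the coordinates of $\xi$ which lie in $K$. Then $C^\sharp\xi=1\otimes\xi\otimes\tau^{1-p}$, and so $\chi_{pm}(\xi)\leq p\chi_m(\xi)-(p-1)\deg\kappa_K$.
\end{proof}

\subsection{Log canonicity as a polynomial identity}
For a logarithmic form $\sigma$ put $u_\sigma=\sigma^r/\theta\in F^*$. Comparing $\theta$ with logarithmic forms is the idea behind Temkin's K\"ahler seminorm \cite{Tem16}. For coprime integers $a,b\geq0$ and $t=b/(a+b)$, consider the following condition.
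\begin{itemize}
\item[$(*_t)$] For every valuation $v$ of $F$, of any rank, which is trivial on $K$, there are a logarithmic form $\sigma$ and an adapted logarithmic form $\xi$ such that $v(u_\sigma^au_\xi^b)\leq0$.
\end{itemize}
Here and below, $\xi$ is omitted when $b=0$.

\begin{lemma}\label{lem:star}
Assume that log resolutions exist in dimension $d$ over $K$.
\begin{enumerate}
\item If $(X_\eta,\Delta_\eta)$ is sub-log canonical, then $(*_0)$ holds.
\item If it is sub-klt and $F/K$ is separable, then $(*_t)$ holds for some $t>0$.
\item If $X_\eta$ is smooth, $\Delta_\eta\geq0$, and the log canonical threshold $c$ of $\Delta_\eta$ is at least one, then $(*_t)$ holds for $t=1-1/c$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Take a log resolution $Y$. On it $\dv\theta\geq-rD$ for a reduced simple normal crossing divisor $D$. Let $y$ be the centre of $v$. Choose regular parameters $x_1,\dots,x_j$ at $y$ whose product vanishes on $D$. Complete them by units $x_{j+1},\dots,x_n$ lifting a separating transcendence basis of the residue field over $k$. Then $\bigwedge dx_i$ generates $\omega_Y$ at $y$. So $\theta/\sigma^r\in\cO_{Y,y}$ for $\sigma=\bigwedge\dlog x_i$, and $v(u_\sigma)\leq0$.

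For $a>0$, apply the same argument to $\theta^a/u_\xi^b$. It produces $\sigma$ as in $(*_t)$ whenever $(X_\eta,\Delta_\eta+\frac b{ra}\dv u_\xi)$ is sub-log canonical at the centre of $v$. In (2) this holds for a fixed $\xi$ and small $b/a$.

In (3), smoothness provides an adapted $\xi$ which generates $\omega$ at the centre of $v$. There $\dv u_\xi=r\Delta_\eta$, so the boundary above is $\Delta_\eta/(1-t)=c\Delta_\eta$. The number $c$ is rational unless $\Delta_\eta=0$. In that case $t=1$ and $v(u_\xi)=0$.
\end{proof}

\begin{proposition}\label{prop:key}
Assume $(*_t)$. Then $A$ can be chosen so that, for every integral structure and every degree function, there is a finite extension $K'\subseteq\KK$ of $K$ with
\[
\deg\ell\geq t\deg\kappa_K+(1-t)\deg\kappa_{K'} .
\]
\end{proposition}
\begin{proof}
Consider the $K$-subalgebra of $F$ generated by all the $u_\sigma^au_\xi^b$. If these elements generated a proper ideal of it, Chevalley's extension theorem would give a valuation which is trivial on $K$ and positive on all of them. This contradicts $(*_t)$. Hence there are finitely many elements $u_j=u_{\sigma_j}^au_{\xi_j}^b$ and an identity
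\begin{equation}\label{eq:identity}
1=\sum_{1\leq|J|\leq D}c_Ju^J,\qquad c_J\in K .
\end{equation}
Choose $A$ such that all $\sigma_j$ and $\xi_j$ lie in $N_1$. Put $s=r(a+b)$, so that $u_j\in R_s$. Let $\beta=\frac1s\min_j\chi_s(u_j)$, and let $\sigma$ and $\xi$ be the forms for which the minimum is attained.

Let $(y_m)_{m\geq1}$ be either of the sequences $\psi_m(\sigma)$ and $\chi_m(\xi)-\deg\kappa_K$, and put $z_m=y_m-m\beta$. Multiply \eqref{eq:identity} by $\sigma$, respectively by $\xi$. For $m>Ds$, regard the term indexed by $J$ as a product of elements of $R_{|J|s}$ and $N_{m-|J|s}$. Lemma \ref{lem:ineq}(1) gives
\[
z_m\geq\min_{1\leq i\leq D}z_{m-is}\qquad\text{for }m>Ds .
\]
So the sequence $(z_m)$ attains a minimum, at some $m_0\leq Ds$. On the other hand $z_{pm}\leq pz_m$ for all $m$, by Lemma \ref{lem:ineq}(4) and $C\sigma=\sigma$, respectively by Lemma \ref{lem:ineq}(5). Thus $z_{m_0}\leq z_{pm_0}\leq pz_{m_0}$, and the minimum is non-negative. In particular
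\[
\psi_1(\sigma)\geq\beta,\qquad\chi_1(\xi)\geq\beta+\deg\kappa_K .
\]
Parts (1)--(3) of Lemma \ref{lem:ineq} now give a field $K'$ such that
\[
s\beta=\chi_s(u_\sigma^au_\xi^b)\geq ra\bigl(\beta+\deg(\kappa_{K'}-\ell)\bigr)+rb\bigl(\beta+\deg(\kappa_K-\ell)\bigr).
\]
The terms with $\beta$ cancel, and the proposition follows.
\end{proof}

\subsection{The proof of the canonical bundle formula}

\begin{theorem}\label{thm:main}
Let $(X_\eta,\Delta_\eta)$ be as in Subsection \ref{ss:forms}, and assume $(*_t)$. Then there are finite purely inseparable extensions $K_i/K$ and positive rational weights $t_i$ with sum one, in which $K$ has weight at least $t$, with the following property.

Let $\phi\colon X\to Z$ be any contraction and $(X,\Delta)$ any sub-log pair with generic fibre $(X_\eta,\Delta_\eta)$ and with $K_X+\Delta\sim_\Q\phi^*L$. Let $\bT$ be the corresponding weighted cover of $Z$. Then $L\sim_\Q K_\bT+B$ for a $\Q$-divisor $B$ such that
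\begin{equation}\label{eq:main}
a(P;\bT,B)\leq\frac{a(E;X,\Delta)-1}e+\sum_i\frac{t_i}{\lcm(e,e_i)}
\end{equation}
for every prime divisor $E$ over $X$ with $\ord_E|_K=e\ord_P$ and $e\geq1$.
\end{theorem}
\begin{proof}
Let $\Pi$ have one place $(P,e)$ for each divisorial valuation $\ord_E$ of $F/k$ which is non-trivial on $K$, where $\ord_E|_K=e\ord_P$. At this place, give $R_m$ and $N_m$ the norm $\frac1e\ord_E$ (Lemma \ref{lem:norm}), and put $\ell=\frac1{re}\ord_E\theta$. Conditions (a) and (c) of Definition \ref{def:structure} hold with equality, and (b) is \eqref{eq:cartier}.

By Proposition \ref{prop:key}, Lemma \ref{lem:sep} applies to $\ell$ and the classes $t\kappa_K+(1-t)\kappa_{K'}$. So $\ell-\sum t_i\kappa_{K_i}$ is effective for some fields and weights as in the statement. Choose non-zero forms $\tau_i\in\omega_{K_i}$. By \eqref{eq:omega}, effectivity means that there is $h\in K^*\otimes\Q$ such that for all $E$
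\begin{equation}\label{eq:universal}
\frac{\ord_E\theta}{re}\geq\ord_Ph+\sum_it_i\left(\frac{\ord_{P_i}\tau_i+1}{e_i}-\frac1{\lcm(e,e_i)}\right).
\end{equation}
Here $P_i$ is the prime divisor of $K_i$ over $P$. Nothing so far depends on $X$ or $Z$.

Now let $\phi$ be given. Represent $K_X$ by $\frac1r\dv\theta$. Then $K_X+\Delta$ is vertical. Since $H^0(X_\eta,\cO)=K$, we can change $L$ within its $\Q$-linear equivalence class so that $K_X+\Delta=\phi^*L$. Represent $K_{T_i}$ by $\dv\tau_i$, and put $B=L-K_\bT-\dv h$. The coefficient of $P$ in $K_{\bT'}$ is $\sum t_i\ord_{P_i}(\tau_i)/e_i$. Hence
\begin{align*}
a(P;\bT,B)&=\ord_Ph+\sum_it_i\frac{\ord_{P_i}\tau_i+1}{e_i}-\ord_PL,\\
a(E;X,\Delta)-1&=\tfrac1r\ord_E\theta-e\ord_PL .
\end{align*}
So \eqref{eq:universal} is exactly \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmi:main}]
Apply Theorem \ref{thm:main} with the value of $t$ supplied by Lemma \ref{lem:star}. This gives (2) and (3). The sum in \eqref{eq:main} is at most $1/e$, which gives (1).

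The same sum is also at most $w_P$. Let $P$ be a prime divisor on $Z$, and take a prime divisor $E$ on $X$ which dominates it. Then \eqref{eq:main} gives $\coeff_PB\geq\frac1e\coeff_E\Delta\geq0$.
\end{proof}

Over a curve, all covers are powers of Frobenius and the formula becomes explicit.

\begin{corollary}
In Theorem \ref{thmi:main}, let $Z$ be a projective curve of genus $g$. There is a rational number $w\in(0,1]$, depending only on the generic fibre, such that
\[
L\sim_\Q wK_Z+\sum_{P\in Z}\max(w-c_P,0)\,P+M,\qquad M\geq0 .
\]
If $K_X+\Delta\equiv0$, then $g\leq1$, and at most $2-2g$ fibres contain a non-klt centre of $(X,\Delta)$.
\end{corollary}
\begin{proof}
A cover of degree $q$ is totally ramified everywhere and has canonical class $K_Z/q$. So $K_\bT\sim_\Q wK_Z$ and $w_P=w$, where $w=\sum t_i/\deg f_i$. For the last assertion take degrees, noting that $c_P\leq0$ if the fibre over $P$ contains a non-klt centre.
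\end{proof}

\section{The formula without resolution of singularities}\label{s:nores}
Resolutions were used only in Lemma \ref{lem:star}. The following weaker statement needs none. Log discrepancies of arbitrary valuations in characteristic $p$ are studied in \cite{Tem16,Can17}. We keep the notation of Subsection \ref{ss:forms}.

\begin{proposition}\label{prop:divisorial}
Suppose that a real valuation $v$ of $F$, trivial on $K$, satisfies $\gamma=\inf_\sigma v(u_\sigma)>0$, the infimum being over all logarithmic forms. Then $(X_\eta,\Delta_\eta)$ is not sub-log canonical.
\end{proposition}
\begin{proof}
Put $N=2nr$ and choose $\epsilon>0$ with $np\epsilon<\gamma/N$. Take $\sigma=\bigwedge\dlog x_i$ with $v(u_\sigma)<\gamma+r\epsilon$. Then $v(\sigma'/\sigma)\geq-\epsilon$ for every logarithmic form $\sigma'$. Let $\delta_i=x_i\partial/\partial x_i$. Replacing $x_i$ by $g\in F^*$ in $\sigma$ gives $(\delta_ig/g)\sigma$. So $v(\delta_ig)\geq v(g)-\epsilon$.

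\emph{Step 1: Taylor expansions.} The projection of $F$ onto the summand $F^px^I$ is $\prod_i(1-(\delta_i-I_i)^{p-1})$. It lowers $v$ by at most $n(p-1)\epsilon$. By induction, for every power $q$ of $p$, the terms of the expansion $g=\sum_{0\leq I_i<q}g_I^qx^I$ satisfy
\begin{equation}\label{eq:components}
v(g_I^qx^I)\geq v(g)-n(q-1)\epsilon .
\end{equation}
Extend $v$ to $F'=F(\pi)$, where $\pi^N=u_\sigma$. Let $(\cO,\mathfrak m)$ be its valuation ring. Note that $v(\pi)>np\epsilon$. Let $\iota\colon F\to F'[[S_1,\dots,S_n]]$ be the $k$-homomorphism which lifts the inclusion and has $\iota(x_i)=x_i(1+\pi S_i)$.

For $J\neq0$, choose $q$ with $|J|<q\leq p|J|$. The coefficient of $S^J$ in $\iota(g)$ is $\pi^{|J|}\sum_I\binom IJg_I^qx^I$. By \eqref{eq:components} its value is at least $v(g)+|J|(v(\pi)-np\epsilon)$. Thus for all $g\in F^*$ we have $\iota(g)/g\in1+\mathfrak m[[S]]$, and the values of the coefficients tend to infinity.

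\emph{Step 2: the coefficients of $s=\iota(g)/g$ lie in a finitely generated subring of $\cO$.} This is a form of Eisenstein's theorem on algebraic power series. Choose $Q_0\in k[x][Y]$ with $Q_0(x,g)=0$ and $\partial_YQ_0(x,g)\neq0$. Let $Q(Y)\in\cO[S][Y]$ be a non-zero scalar multiple of $Q_0(\iota(x),gY)$. Then $Q(s)=0$. By Step 1 applied to $\partial_YQ_0(x,g)$, the series $Q'(s)$ is divisible in $\cO[[S]]$ by its constant term $c\neq0$.

Write $s=s_0+cz$, where $s_0$ is a polynomial truncation and $z\in\cO[[S]]$ has no constant term. Then $Q'(s_0)=ca_1$ with $a_1\in\cO[S]$ and $a_1(0)=1$. Expand $Q(s_0+cz)=0$ and divide by $c^2$. We get $\sum_ja_jz^j=0$, where $a_j\in\cO[S]$ for $j\geq1$, and hence also for $j=0$. As $a_1(0)=1$, the coefficients of $z$ are recursively integer polynomials in the finitely many coefficients of the $a_j$.

\emph{Step 3: specialisation.} Let $\Sigma\subseteq F^*$ be a finite set containing $u_\sigma$, generators of the field $F$ over $k$, and a transcendence basis of $K/k$. By Step 2 there is a finitely generated $K$-algebra $\mathcal B\subseteq\cO$, with fraction field $F'$, containing $\pi$ and the coefficients of $\iota(g)/g$ for all $g\in\Sigma$. The ideal $\mathfrak m\cap\mathcal B$ is non-zero. Its normalised blow-up provides a divisorial valuation $v'$ of $F'$ which is non-negative on $\mathcal B$ and positive on this ideal. In particular $v'$ is trivial on $K$.

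Let $\widetilde v$ be the Gauss extension of $v'$ to the fraction field of $\cO_{v'}[[S]]$. This field contains $\iota(F)$. Put $w=\widetilde v\circ\iota$. For $g\in\Sigma$ we have $\widetilde v(\iota(g)/g-1)>0$. So $w(u_\sigma)=Nv'(\pi)>0$. Also the chosen transcendence basis of $K$ has algebraically independent $w$-residues, so $w$ is trivial on $K$. The valuation $\widetilde v$ is divisorial on $F'(S)$, and hence on its finite extension generated by $\iota(F)$. Therefore $w$ is divisorial, a multiple of $\ord_E$ for some prime divisor $E$ over $X_\eta$.

We have $\iota\circ\delta_i=\pi^{-1}(1+\pi S_i)\,\partial/\partial S_i\circ\iota$. Hence $w(\delta_ig)\geq w(g)-v'(\pi)$ for all $g$. For any logarithmic form $\sigma'=\bigwedge\dlog y_j$ we have $\sigma'/\sigma=\det(\delta_iy_j/y_j)$, and so
\[
w(u_{\sigma'})\geq(N-nr)\,v'(\pi)>0 .
\]
If the $y_j$ are coordinates at $E$, then $\ord_Eu_{\sigma'}=-r\,a(E;X_\eta,\Delta_\eta)$. Thus this log discrepancy is negative.
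\end{proof}

\begin{proof}[Proof of Theorem \ref{thmi:nores}]
We work in the setting of Remark \ref{rem:sheaves}. Choose $r$ and $\theta$ such that $rL$ is Cartier and $\dv\theta=r(\phi^*L-\Delta)$ on $X$. Choose an effective $\phi$-ample Cartier divisor $A$ on $X$ such that $X_\eta\setminus A=\Spec R$ is regular and disjoint from $\Supp\Delta$, and such that $N_1$ contains a logarithmic form. Then $R=\bigcup R_m$. The sheaves $\phi_*\cO_X(mA)$ and $\phi_*\omega_X(mA)$, with $\ell=L$, define an integral structure. Condition (b) holds because $C$ respects these sheaves.

Suppose that the theorem fails. Lemma \ref{lem:sep} gives a degree function with $\deg K_T>\deg(L+H)$ for all covers $T$. For every $D$, the classes $mH\pm D$ are effective when $m\gg0$. So $\deg H>0$, and we may replace $\deg$ by the real-valued degree function $D\mapsto\inf\{c\in\Q\mid\deg D\leq c\deg H\}$. Now $\deg(K_T-L)\geq1$ for all $T$.

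For $h\in R_m$ put $\widehat\chi_m(h)=\lim_j\chi_{jm}(h^j)/j$. The limit exists in $\R\cup\{\infty\}$ by superadditivity, and it is at least $\chi_m(h)$. Let $h\neq0$, and let $\sigma$ be a logarithmic form with $h\sigma\in N_m$. For every power $q$ of $p$, parts (4) and (1) of Lemma \ref{lem:ineq} give
\[
q\,\psi_m(h\sigma)\geq\psi_{qm}(h^q\sigma)\geq\chi_{(q-1)m}(h^{q-1})+\psi_m(h\sigma).
\]
Hence $\psi_m(h\sigma)\geq\widehat\chi_m(h)$. In particular $\widehat\chi_1(1)$ is finite. Parts (2) and (3) of the same lemma now give $\widehat\chi_{rm}(h^ru_\sigma)\geq r\widehat\chi_m(h)+r$.

For $h\in R$, let $\nu(h)\in\R\cup\{\infty\}$ be the limit of the non-decreasing sequence $\widehat\chi_m(h)-m\widehat\chi_1(1)$. Then $\nu$ vanishes on $K^*$, $\nu(0)=\infty$, and
\begin{gather}
\nu(g+h)\geq\min(\nu(g),\nu(h)),\quad\nu(gh)\geq\nu(g)+\nu(h),\quad\nu(h^j)=j\nu(h),\notag\\
\nu(h^ru_\sigma)\geq r\nu(h)+r\quad\text{whenever $h\sigma$ is regular on $\Spec R$.}\label{eq:gain}
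\end{gather}
We follow Berkovich's proof that spectra are non-empty \cite[Theorem 1.2.1]{Ber90}. By Zorn's lemma, replace $\nu$ by a maximal function with all these properties. If $\nu(g)<\infty$, then $h\mapsto\lim_j(\nu(g^jh)-j\nu(g))$ has the same properties and dominates $\nu$. It therefore equals $\nu$, and so $\nu(gh)=\nu(g)+\nu(h)$. Thus $\nu$ is multiplicative, and $\mathfrak p=\nu^{-1}(\infty)$ is a prime ideal.

Suppose that $\mathfrak p\neq0$. Choose $x_1\in\mathfrak p$ and $x_2,\dots,x_n\in R\setminus\mathfrak p$ whose differentials form a basis at $\mathfrak p$, and let $\sigma=\bigwedge\dlog x_i$. For a suitable $g\in R\setminus\mathfrak p$ and $h=gx_1$, the form $h\sigma$ is regular on $\Spec R$ and generates $\omega$ at $\mathfrak p$. Then $h\in\mathfrak p$ and $h^ru_\sigma\notin\mathfrak p$, against \eqref{eq:gain}.

So $\nu$ extends to a real valuation of $F$, trivial on $K$. By \eqref{eq:gain}, $\nu(u_\sigma)\geq r$ for all $\sigma$. This contradicts Proposition \ref{prop:divisorial}.
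\end{proof}

\section{The number of covers}\label{s:example}
Our examples are built from varieties of unseparated flags \cite{HL93}, by a construction modelled on \cite[Example 3.5]{Wit21}. For $e\geq0$ let
\[
Z_e=\Bigl\{\textstyle\sum_{j=0}^2x_jy_j^{p^e}=0\Bigr\}\subseteq\PP^2_x\times\PP^2_y .
\]
This is a $\PP^1$-bundle over $\PP_y^2$. Raising the $x$-coordinates to $p$-th powers gives covers $Z_{e-1}\to Z_e$ of degree $p$, through which we identify all the groups $\Cl(Z_e)_\Q$. Let $\alpha$ and $\beta$ be the hyperplane classes of $\PP^2_x$ and $\PP^2_y$ on the flag variety $Z_0$, and let $\gamma=\beta-2\alpha$. Then
\[
K_{Z_e/\PP^2_y}=p^e\gamma,\qquad K_{Z_e}=p^e\gamma-3\beta .
\]
On a product $Z=\prod_{i=1}^dZ_{e_i}$, the effective cone is closed and is spanned by the $\alpha_i$ and $\beta_i$. We use the degree function with $\deg\alpha_i=1$ and $\deg\beta_i=2$, in the setting of Remark \ref{rem:sheaves}. It is positive on non-zero effective divisors and vanishes on the $\gamma_i$.

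\begin{lemma}\label{lem:covers}
Let $f\colon T\to Z$ be a cover with $\deg K_T\leq\deg K_Z$. Then $T=\prod Z_{j_i}$ for some $0\leq j_i\leq e_i$. In particular $\deg K_T=\deg K_Z$.
\end{lemma}
\begin{proof}
Let $\Omega'\subseteq\Omega_Z$ be the pull-back of the cotangent bundle of $(\PP_y^2)^d$. It embeds in $\bigoplus\cO(-\beta_i)^{\oplus3}$, so $\mu_{\max}(\Omega')<0$. The quotient is a sum $\bigoplus\omega_i$ of line bundles of classes $p^{e_i}\gamma_i$. Hence $\mu_{\max}(\Omega_Z)\leq0$.

As in \cite{MR83}, it follows that the Harder--Narasimhan filtration of any torsion-free sheaf $V$ on $Z$ is defined over $K$. Indeed, let $G$ be one of its steps, and suppose that $\Fr^{j*}G$ is defined over $K$ with $j\geq1$. The canonical connection gives a morphism $\Fr^{j*}G\to\Fr^{j*}(V/G)\otimes\Omega_Z$. It vanishes by Proposition \ref{prop:tensor}, and Cartier descent lowers $j$.

Consequently $\Fr^j_*\Omega_Z$ has no subsheaf of positive degree. Otherwise it would have a non-zero subsheaf $G$ with $\mu_{\min}(G)>0$, and adjunction would give a non-zero map $\Fr^{j*}G\to\Omega_Z$. The same then holds for $\Fr^j_*\cO_Z/\Fr_*\cO_Z$, which is filtered by the sheaves $\Fr_*^l\cO_Z/\Fr_*^{l-1}\cO_Z\subseteq\Fr^l_*\Omega_Z$.

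Assume that $T\neq Z$. Let $f_1\colon T_1\to Z$ be the non-trivial cover with function field $k(T)\cap K^{1/p}$. The duality $(f_*\cO_T)^\vee=f_*\omega_{T/Z}$ gives $c_1(f_*\cO_T)=\frac12[k(T):K](K_Z-K_T)$, which has non-negative degree. For $j\gg0$, the sheaf $f_{1*}\cO_{T_1}$ is the kernel of $f_*\cO_T\to\Fr^j_*\cO_Z/\Fr_*\cO_Z$. So it has non-negative degree as well, that is, $\deg K_{T_1}\leq\deg K_Z$.

Let $\cG\subseteq\Omega_Z$ be the saturated subsheaf spanned by the differentials of the elements of $k(T_1)^p\subseteq K$. By the correspondence between covers of height one and foliations (\cite{Eke87}, see also \cite[Section 3.1]{CWZ23}), $\cG$ determines $T_1$, and
\[
K_{T_1}=K_Z-\tfrac{p-1}p\,c_1(\cG).
\]
So $\cG$ has non-negative degree, which forces $\cG\cap\Omega'=0$. Some projection $\cG\to\bigoplus_{i\in I}\omega_i$ is then generically bijective. Its determinant vanishes on a divisor of degree at most zero, so it is an isomorphism.

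There are no non-zero maps from $\omega_i$ to $\Omega'$, or to $\omega_{i'}$ for $i'\neq i$. Thus $\cG$ is the sum of splittings of the maps $\Omega_Z\to\omega_i$ for $i\in I$, and each such splitting is unique. If $e_i=0$ there is none. Indeed, the tangent bundle of $Z$ is globally generated on a copy of the $i$-th factor, whereas $-\gamma$ is not effective. If $e_i\geq1$, apply this analysis to the cover which replaces $Z_{e_i}$ by $Z_{e_i-1}$. It shows that this cover corresponds to the splitting of $\omega_i$.

Hence $T_1$ is obtained by lowering $e_i$ by one for each $i\in I$, and $\deg K_{T_1}=\deg K_Z$. We replace $Z$ by $T_1$ and conclude by induction on the degree of $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmi:example}]
Let $X_e=Z_e\times_{\PP^2_y}Z_0$, with coordinates $(x,x',y)$. It is a $\PP^1$-bundle over $Z_e$. Let $S\subseteq X_e$ be the graph of $Z_0\to Z_e$, which is a smooth divisor. Write $\alpha,\beta,\gamma$ for the classes pulled back from $Z_e$, and $\alpha'$ for the hyperplane class in $x'$.

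The vectors $x$ and $x'^{p^e}$ are both orthogonal to $y^{p^e}$. So their cross product is $s\cdot y^{p^e}$, where $s$ is an equation of $S$. Hence $S\sim_\Q p^e(\alpha+\alpha'-\beta)$. Since $K_{X_e/Z_e}=\beta-2\alpha'$, we get
\[
K_{X_e/Z_e}+\tfrac2{p^e}S\sim_\Q-\gamma .
\]
Fix a power $q>2d$ of $p$, and define $e_i$ by $p^{e_i}=q^i$ for $1\leq i\leq d$. Put $X=\prod X_{e_i}$, $Z=\prod Z_{e_i}$ and $\Delta=\sum\frac2{q^i}S_i$. The pair is simple normal crossing and klt, and $L=K_Z-\sum\gamma_i$.

Suppose that $L-K_\bT$ is pseudo-effective, where $\bT=\sum t_lT_l$. Lemma \ref{lem:covers} gives $\deg K_{T_l}\geq\deg K_Z=\deg L$ for all $l$. So equality holds throughout, $L\sim_\Q K_\bT$, and $T_l=\prod_iZ_{j_{il}}$. Comparing the coefficients of $\gamma_i$, we find
\[
\sum_lt_l\,(q^i-p^{j_{il}})=1\qquad(1\leq i\leq d).
\]
Each bracket is either zero or lies in $[q^i/2,q^i)$, and it is zero when $T_l=Z$. If fewer than $d$ of the covers were different from $Z$, then for each $i$ one of these covers would have weight in the interval $\bigl(\frac1{dq^i},\frac2{q^i}\bigr]$. These $d$ intervals are disjoint, which is a contradiction.
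\end{proof}

\begin{thebibliography}{CWZ23}

\bibitem[Amb04]{Amb04} F.~Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004).

\bibitem[And09]{And09} Y.~Andr\'e, \emph{Slope filtrations}, Confluentes Math. \textbf{1} (2009).

\bibitem[Ben23]{Ben23} M.~Benozzo, \emph{On the canonical bundle formula in positive characteristic}, arXiv:2305.19841.

\bibitem[Ber90]{Ber90} V.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[Can17]{Can17} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[Che09]{Che09} H.~Chen, \emph{Maximal slope of tensor product of Hermitian vector bundles}, J. Algebraic Geom. \textbf{18} (2009).

\bibitem[CJS20]{CJS20} V.~Cossart, U.~Jannsen and S.~Saito, \emph{Desingularization: invariants and strategy}, Lecture Notes in Math. 2270, Springer, 2020.

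\bibitem[CM20]{CM20} H.~Chen and A.~Moriwaki, \emph{Arakelov geometry over adelic curves}, Lecture Notes in Math. 2258, Springer, 2020.

\bibitem[CP19]{CP19} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019).

\bibitem[CTX15]{CTX15} P.~Cascini, H.~Tanaka and C.~Xu, \emph{On base point freeness in positive characteristic}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{48} (2015).

\bibitem[CWZ23]{CWZ23} J.~Chen, C.~Wang and L.~Zhang, \emph{On canonical bundle formula for fibrations of curves with arithmetic genus one}, arXiv:2308.08927.

\bibitem[DS17]{DS17} O.~Das and K.~Schwede, \emph{The $F$-different and a canonical bundle formula}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017).

\bibitem[Eji17]{Eji17} S.~Ejiri, \emph{Weak positivity theorem and Frobenius stable canonical rings of geometric generic fibers}, J. Algebraic Geom. \textbf{26} (2017).

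\bibitem[Eke87]{Eke87} T.~Ekedahl, \emph{Foliations and inseparable morphisms}, Algebraic geometry, Bowdoin 1985, Proc. Sympos. Pure Math. 46, 1987.

\bibitem[EP23]{EP23} S.~Ejiri and Zs.~Patakfalvi, \emph{The Demailly--Peternell--Schneider conjecture is true in positive characteristic}, arXiv:2305.02157.

\bibitem[FM00]{FM00} O.~Fujino and S.~Mori, \emph{A canonical bundle formula}, J. Differential Geom. \textbf{56} (2000).

\bibitem[HL93]{HL93} W.~Haboush and N.~Lauritzen, \emph{Varieties of unseparated flags}, Contemp. Math. 153, 1993.

\bibitem[Kem78]{Kem78} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978).

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Lan04]{Lan04} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. \textbf{159} (2004).

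\bibitem[MR83]{MR83} V.~B.~Mehta and A.~Ramanathan, \emph{Homogeneous bundles in characteristic $p$}, Lecture Notes in Math. 997, Springer, 1983.

\bibitem[Pot20]{Pot20} J.~Pottharst, \emph{Harder--Narasimhan theory}, arXiv:2003.11950.

\bibitem[RR84]{RR84} S.~Ramanan and A.~Ramanathan, \emph{Some remarks on the instability flag}, T\^ohoku Math. J. \textbf{36} (1984).

\bibitem[Tem16]{Tem16} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, Nonarchimedean and tropical geometry, Springer, 2016.

\bibitem[Wit21]{Wit21} J.~Witaszek, \emph{On the canonical bundle formula and log abundance in positive characteristic}, Math. Ann. \textbf{381} (2021), arXiv:1711.04380.

\end{thebibliography}
\end{document}
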